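\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\CM}{{\mathcal M}}
\newcommand{\mm}{{\mathfrak m}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{defi}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem*{manecon}{Ma\~n\'e's Conjecture}
\newtheorem{corollary}{Corollary}

\begin{document}

\title[Ma\~n\'e's Conjecture on Surfaces of Higher Genus]{Ma\~n\'e's Conjecture on Surfaces of Higher Genus and Hyperbolicity of Typical Cantori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ma\~n\'e conjectured that after the addition of a generic smooth potential, a Tonelli Lagrangian has a unique minimizing measure, carried by an equilibrium or a periodic orbit. On surfaces this was known in the $C^2$ topology. We prove it in the $C^\infty$ topology on every closed orientable surface of genus at least two. The conclusion holds for an open dense set of potentials, and also for almost every potential. On the torus, the only other possibility for a typical potential is a minimal invariant torus. We also show that the cantori of a typical twist map are uniformly hyperbolic, apart from a set of rotation numbers of Hausdorff dimension at most $1/2$.
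\end{abstract}

\maketitle

\section{Introduction}\label{sec.1}

This paper is about the expectation that the minimizers of a typical variational problem have simple dynamics. Its best known expression is a conjecture of Ma\~n\'e \cite{M1, M2}. Take a Tonelli Lagrangian on a closed manifold and minimize the average action among the invariant measures of its flow. The conjecture predicts that once a generic $C^\infty$ potential is added, the minimum is attained on a single equilibrium or periodic orbit.

The difficulty is that of a closing lemma. A recurrent minimizing orbit has to be closed up, and the smoother the perturbation, the better the recurrence that is needed. Figalli and Rifford \cite{FR} obtained closing results for potentials that are small in $C^1$ or, under further hypotheses, in $C^2$. Contreras, Figalli, and Rifford \cite{CFR} showed that Aubry sets on surfaces are $C^2$ generically hyperbolic. Combining this with the methods of \cite{C1}, Contreras \cite{C2} proved the conjecture on surfaces in the $C^2$ topology. For work on surfaces in which the cohomology class is varied, see \cite{Mas}. As far as we know, the conjecture was open in the $C^k$ topology, for every $k \ge 3$, on every orientable surface other than the sphere.

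We prove the conjecture in its original $C^\infty$ form on all closed orientable surfaces of genus at least two (Theorem~\ref{t.mane}). We also prove that periodicity has probability one when the potential is a smooth random Fourier series. On the torus we fall short of the conjecture: we exclude Cantor sets, but not minimal invariant tori. Non-orientable surfaces and higher dimensions are not treated.

The plan of the proof has a parallel in spectral theory. Avila, Damanik, and Zhang \cite{ADZ} proved that the density of states measure of a Schr\"odinger operator over a subshift is singular under polynomial complexity and transitivity assumptions. They show, by monotonicity, that a word of length $n$ confines the energy to an extremely small set, and they observe that there are too few words to make up for this. A minimizing set on a surface is also coded by a subshift, and its complexity is linear. We show, again by monotonicity, that for a typical potential a word of length $n$ confines the \emph{position}: two occurrences of the word within time $O(n)$ pass within $e^{-c\sqrt n}$ of each other. Since there are few words, such repetitions exist for every $n$. They produce rational approximations that no aperiodic system can have.

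In \cite{ADZ} the exponential estimates come from Kotani's theorem. Our substitute is the almost everywhere second order regularity of the minimal action, which is a concave function of the potential. First order regularity underlies Ma\~n\'e's generic uniqueness theorem \cite{M1}. The use of second order regularity to rule out very good periodic approximation is an idea from ergodic optimization; see Gao, Shen, and Zhang \cite{GSZ}, and \cite{BZ} for an earlier almost sure periodicity theorem. Our comparison of a bulk response with a boundary cost is in the spirit of Aizenman and Wehr \cite{AW}.

The second setting we consider is that of twist maps. Here one asks whether the Aubry--Mather Cantor sets, or cantori, are hyperbolic; see \cite{Ar} for a discussion. This is so for the standard map at large coupling \cite{G}. For a generic map it is so on an open dense set of rotation numbers \cite{LC}, but that result gives no information on the measure of the set. By excluding a small set of potentials for each Sturmian word and counting the words, we obtain uniform hyperbolicity of the cantori of a typical smooth twist map, outside a set of rotation numbers of dimension at most $1/2$ (Theorem~\ref{t.cantori}).

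Section~\ref{sec.2} contains the results we quote and two elementary lemmas that serve both settings. Section~\ref{sec.3} is devoted to Ma\~n\'e's conjecture, and Section~\ref{sec.4} to twist maps.

\section{Preliminaries}\label{sec.2}

Let $M$ be a closed connected manifold. A \emph{Tonelli Lagrangian} is a function $L \in C^\infty(TM)$ that is superlinear and has positive definite Hessian on each fiber. A compactly supported probability measure $\nu$ on $TM$ is \emph{closed} if $\int df_x(v) \, d\nu = 0$ for all $f \in C^1(M)$. For example, the time average along a closed piecewise $C^1$ curve is closed. Put
$$
\mm(L) = \inf \Big\{ \int L \, d\nu : \nu \text{ closed} \Big\},
$$
and call a closed measure \emph{minimizing} if it attains the infimum. Functions on $M$ are regarded as functions on $TM$.

Part (a) of the following statement is due to Mather and Ma\~n\'e \cite{Mat, M1}; see \cite{FS} for closed measures. Part (b) is Bernard's theorem \cite{Be}.

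\begin{prop}\label{p.mather}
{\rm (a)} Minimizing measures exist, and they are invariant under the Euler--Lagrange flow.

{\rm (b)} There is $u \in C^{1,1}(M)$ such that
\begin{equation}\label{e.sub}
L(x,v) - du_x(v) \ge \mm(L) \quad \text{for all } (x,v) \in TM.
\end{equation}
\end{prop}

Fix such a $u$. The equation $\partial_v L(x,X(x)) = du_x$ defines a Lipschitz vector field $X$ on $M$, whose flow we denote by $\varphi_t$. Equality in \eqref{e.sub} forces $v = X(x)$, and a closed measure is minimizing exactly when equality holds on its support. Hence the support of a minimizing measure is the graph of $X$ over a compact $\varphi$-invariant set $K \subset M$. The $\varphi$-orbits in $K$ solve the Euler--Lagrange equation, and every $\varphi$-invariant probability measure on $K$ lifts to a minimizing measure.

The \emph{Aubry set} consists of the points of $TM$ at which equality holds in \eqref{e.sub} for every choice of $u$. We will use the following result of Contreras and Iturriaga \cite{CI}; see also \cite{FR, C2}. Hyperbolicity of a periodic orbit is understood within its energy level.

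\begin{prop}\label{p.ci}
Suppose the Aubry set of $L$ is an equilibrium or a periodic orbit. Then for every $k$ there are $V \in C^\infty(M)$ of arbitrarily small $C^k$ norm such that the Aubry set of $L+V$ is a hyperbolic equilibrium or a hyperbolic periodic orbit. The latter property persists when a potential of small $C^2$ norm is added.
\end{prop}

We turn to the two lemmas. Let $A$ and $G$ be real functions on a set $Z$, with $A$ bounded below and $|G| \le B$. Write $A_s = A + sG$ and $\Phi(s) = \inf_Z A_s$. We say that $s \in \R$ is \emph{$\Lambda$-regular} if
$$
\Phi(s+t) + \Phi(s-t) - 2\Phi(s) \ge - \Lambda^2 t^2 \quad \text{for all } t \in \R.
$$

\begin{lemma}\label{l.regular}
{\rm (a)} The set of $s$ that are not $\Lambda$-regular has Lebesgue measure at most $C B \Lambda^{-2}$, where $C$ is an absolute constant.

{\rm (b)} If $s$ is $\Lambda$-regular and $z$ minimizes $A_s$, then for every $z' \in Z$,
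$$
|G(z') - G(z)| \le 2 \Lambda \big( A_s(z') - A_s(z) \big)^{1/2}.
$$
\end{lemma}

\begin{proof}
The function $\Phi$ is concave and $B$-Lipschitz, so $\sigma = -\Phi''$ is a positive measure of mass at most $2B$. For $t > 0$ the second difference above is at least $-t \, \sigma([s-t,s+t])$. If $s$ is not regular, we therefore have $\sigma([s-t,s+t]) > \Lambda^2 t$ for some $t > 0$. The Hardy--Littlewood maximal inequality gives (a).

For (b), add the inequalities $A_s(z') + tG(z') \ge \Phi(s+t)$ and $A_s(z) - tG(z) \ge \Phi(s-t)$, and use $A_s(z) = \Phi(s)$. This yields
$$
\Lambda^2 t^2 + t \big( G(z') - G(z) \big) + A_s(z') - A_s(z) \ge 0
$$
for all $t$, so the discriminant of this quadratic is not positive.
\end{proof}

\begin{lemma}\label{l.decay}
Let $n \ge 24$, $\Lambda \ge 1$, and $\delta_0, \ldots, \delta_n \in [0,1]$. Suppose that
$$
\sum_{a < i < b} \delta_i \le \Lambda (\delta_a + \delta_{a+1} + \delta_{b-1} + \delta_b) \quad \text{whenever } 0 \le a < b \le n.
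$$
Then $\delta_i \le (n+1) e^{-n/(16 \Lambda)}$ for $n/3 \le i \le 2n/3$.
\end{lemma}

\begin{proof}
Let $s_k = \sum_{i=k}^{n-k} \delta_i$. For $k \le n/2 - 2$ the hypothesis gives $s_{k+2} \le s_{k+1} \le \Lambda (s_k - s_{k+2})$. Hence $s_{k+2} \le \frac{\Lambda}{\Lambda+1} s_k \le e^{-1/(2\Lambda)} s_k$. Iterate this $\lfloor n/6 \rfloor \ge n/8$ times, starting from $s_0 \le n+1$.
\end{proof}

Finally, we fix the meaning of ``almost every potential.'' Embed $M$ smoothly in a torus $\T^N = \R^N/\Z^N$, let $\gamma_k = e^{-|k|^{1/8}}$, and set
\begin{equation}\label{e.random}
V_\xi(x) = \sum_{k \in \Z^N} \gamma_k \big( \xi_k \cos (2\pi k \cdot x) + \xi_k' \sin (2\pi k \cdot x) \big),
\end{equation}
where the $\xi_k, \xi_k'$ are independent and uniform in $[-1,1]$. The series converges in $C^\infty(M)$, and its sum lies in any given neighborhood of $0$ with positive probability. A property that holds almost surely for $V_0 + V_\xi$, whatever $V_0$ is, is therefore dense in $C^\infty(M)$. It is also prevalent in the sense of \cite{HSY}.

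\section{Ma\~n\'e's Conjecture}\label{sec.3}

\subsection{The Conjecture and the Result}

The conjecture of \cite{M1, M2} reads as follows.

\begin{manecon}
For every Tonelli Lagrangian $L$ on a closed manifold $M$, there is a residual set of $V \in C^\infty(M)$ such that $L+V$ has a unique minimizing measure, and this measure is supported on an equilibrium or a periodic orbit.
\end{manecon}

Only potentials are allowed as perturbations. In particular, one may not add a closed one-form in order to move the rotation vector. On the sphere the conjecture follows from the Poincar\'e--Bendixson theorem, while every orientable surface of positive genus carries Lipschitz flows with aperiodic minimal sets.

\begin{theorem}\label{t.mane}
Let $L$ be a Tonelli Lagrangian on a closed connected orientable surface $M$ other than the torus.

{\rm (a)} Almost surely, $L + V_\xi$ has a unique minimizing measure, and this measure is supported on an equilibrium or a periodic orbit.

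{\rm (b)} The set of $V$ for which the Aubry set of $L+V$ is a hyperbolic equilibrium or a hyperbolic periodic orbit is open and dense in $C^\infty(M)$. In particular, Ma\~n\'e's conjecture holds on $M$.
\end{theorem}

Here is an outline of the argument. For almost every potential, the action grows quadratically as one moves away from the minimizing measure. Suppose that this measure lives on a Cantor family of orbits, and consider the return map to a transversal. An orbit that comes back within $\delta$ after $q$ returns can be closed at a cost of $O(\delta^2)$. By quadratic growth, a fixed observable of mean zero then sums to $O(\sqrt q \, \delta)$ along it.

Since a Cantor set has gaps, the observable can be chosen to increase near every point of the set. As long as two pieces of orbit have the same itinerary, one stays to the left of the other, so the differences of the observable add up without cancellation. The sum of the distances between the two pieces is thus at most $C\sqrt q$ times the distances at the two ends, and Lemma~\ref{l.decay} applies. Linear complexity provides a common itinerary of length $n$ with $q = O(n)$, which is much longer than $\sqrt q$.

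\subsection{Quadratic Growth of the Action}

For probability measures on $TM$, write $\hat\nu(k) = \int e^{-2\pi i k \cdot x} \, d\nu(x,v)$ and
$$
D(\nu,\mu) = \sup_{k \in \Z^N} \gamma_k |\hat\nu(k) - \hat\mu(k)|.
$$
If $W$ is a trigonometric polynomial on $\T^N$, then
\begin{equation}\label{e.trig}
\Big| \int W \, d(\nu - \mu) \Big| \le C_W D(\nu,\mu).
\end{equation}
If $f$ is a Lipschitz function on $M$ and $R \ge 1$, then
\begin{equation}\label{e.lip}
\Big| \int f \, d(\nu - \mu) \Big| \le C_f \big( R^{-1} + R^N e^{R^{1/8}} D(\nu,\mu) \big).
\end{equation}
To see this, extend $f$ to a Lipschitz function on $\T^N$ and convolve it with $R^N \phi(R \, \cdot)$, where $\phi$ is a Schwartz function of integral one whose Fourier transform is supported in the unit ball. The result is uniformly within $C_f/R$ of $f$. It has $O(R^N)$ nonzero Fourier coefficients, all bounded and all with $|k| \le R$.

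\begin{defi}
A Tonelli Lagrangian $L$ is called stiff if there are a minimizing measure $\mu$ and a constant $C$ such that for every closed measure $\nu$,
\begin{equation}\label{e.stiff}
D(\nu,\mu) \le C \Big( \int L \, d\nu - \mm(L) \Big)^{1/2}.
\end{equation}
\end{defi}

\begin{lemma}\label{l.stiff}
For every Tonelli Lagrangian $L$, almost surely $L + V_\xi$ is stiff.
\end{lemma}

\begin{proof}
Let $\kappa \in \Z_+$. Fix $k$ and freeze all the random variables except $\xi_k$. We apply Lemma~\ref{l.regular} on the set of closed measures, with
$$
G(\nu) = \int \cos(2\pi k \cdot x) \, d\nu, \qquad s = \gamma_k \xi_k, \qquad A_s(\nu) = \int (L + V_\xi) \, d\nu.
$$
The variable $s$ is uniform on an interval of length $2\gamma_k$. So it fails to be $(\kappa/\gamma_k)$-regular with probability at most $C \gamma_k \kappa^{-2}$. This is a Borel event, since $\mm(L+V)$ is continuous in $V$. The same bound holds for $\xi_k'$.

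As $\sum \gamma_k < \infty$, with probability at least $1 - C\kappa^{-2}$ none of these events occurs. In that case Lemma~\ref{l.regular}(b) gives \eqref{e.stiff} for $L + V_\xi$, with constant $4\kappa$. Now let $\kappa \to \infty$.
\end{proof}

The rest of the argument is deterministic. Our aim is the following statement, which covers the torus as well.

\begin{theorem}\label{t.stiff}
A stiff Tonelli Lagrangian on a closed connected orientable surface $M$ has a unique minimizing measure. Either its support is an equilibrium or a periodic orbit, or $M$ is the torus and the support is a Lipschitz graph over $M$ on which the flow is minimal.
\end{theorem}

\subsection{The Return Map and Its Coding}\label{ss.return}

Let $L$ be as in Theorem~\ref{t.stiff}. By \eqref{e.stiff}, every minimizing measure has the same projection to $M$ as $\mu$. All of them lie on the graph of $X$, so $\mu$ is the only one. Let $K$ be the projection of its support. Every nonempty compact invariant subset of $K$ carries an invariant measure, whose lift must be $\mu$. Hence $K$ is a minimal set of $\varphi$. If $K = M$, then $X$ has no zeros, and $M$ is the torus.

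We assume from now on that \emph{$K$ is not a point, a periodic orbit, or all of $M$}, and we will reach a contradiction. Constants $C, c > 0$ may depend on $L$ and on the objects fixed in this subsection.

The boundary of $K$ is nonempty, compact, and invariant, so it equals $K$. Thus $K$ has empty interior. Near a point of $K$, choose smooth coordinates $(\tau,y) \in [-1,1]^2$, centered at that point, in which $X\tau > 0$. The set $K \cap \{\tau = 0\}$ contains no interval, since flowing an interval would produce interior points. So we can choose an open interval $\Sigma \subset \{0\} \times (-\frac18,\frac18)$ that contains the origin and whose endpoints are not in $K$. We identify points of $\Sigma$ with their $y$-coordinates. The set
$$
\Omega = K \cap \Sigma
$$
is compact and nowhere dense in $\Sigma$.

By minimality, every half-orbit in $K$ meets $\Omega$. These orbits cross $\Sigma$ transversally and avoid its endpoints. Therefore the first return time $r$ and the first return map $P$ to $\Sigma$ are defined and Lipschitz on a compact neighborhood of $\Omega$ in $\Sigma$, and $r$ is bounded above and away from zero there. Because $M$ is orientable, \emph{$P$ is strictly increasing on each interval contained in this neighborhood}.

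The restriction of $P$ to $\Omega$ is a minimal homeomorphism without periodic points. For a function $f$ on $M$, put
$$
f^\sharp(y) = \int_0^{r(y)} f(\varphi_t y) \, dt.
$$
The flow on $K$ is a suspension of $P$. So there is a $P$-invariant probability measure $\lambda$ on $\Omega$, necessarily without atoms, such that
\begin{equation}\label{e.susp}
\int f \, d\mu = \frac{1}{\bar r} \int f^\sharp \, d\lambda, \qquad \bar r = \int r \, d\lambda.
\end{equation}

We will build observables in a flow box. For small $\eta > 0$, the orbit of $y \in \Sigma$ runs to the line $\{\tau = \eta\}$ along a graph $\tau \mapsto (\tau, Y_\tau(y))$. By Gronwall's inequality, the difference quotients of each $Y_\tau$ lie in $[\frac12,2]$ when $\eta$ is small. Let
$$
B_\eta = \{ (\tau, Y_\tau(y)) : 0 < \tau < \eta, \ y \in \Sigma \}.
$$
An orbit crosses $B_\eta$ exactly once between consecutive visits to $\Sigma$. We write $\varrho = 1/X\tau$, which is a positive Lipschitz function on the chart, and we let $b_\eta \ge 0$ be a smooth function of integral one with compact support in $(0,\eta)$.

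\begin{lemma}\label{l.observable}
There are a real trigonometric polynomial $W$, a constant $c > 0$, and disjoint compact intervals $J_1, \ldots, J_d \subset \Sigma$, whose interiors cover $\Omega$, with the following property. On each $J_j$ the map $P$ is increasing, and the function $w = W^\sharp - r \int W \, d\mu$ satisfies
\begin{equation}\label{e.mono}
w(y') - w(y) \ge c (y' - y) \quad \text{for } y < y' \text{ in } J_j.
\end{equation}
\end{lemma}

\begin{proof}
Let $\varepsilon > 0$. Since $\Omega$ is compact and nowhere dense, it is covered by the interiors of finitely many disjoint compact intervals of length less than $\varepsilon$. Hence there is $g \in C_c^\infty(\Sigma)$ with $|g| \le \varepsilon$ and $g' = 1$ near $\Omega$.

Put $W_0(\tau,y) = b_\eta(\tau) g(y)$. For small $\eta$, this smooth function is supported in $B_\eta$, and $g'(Y_\tau(y)) = 1$ for all $\tau \in [0,\eta]$ and all $y$ in a neighborhood of $\Omega$. There we have
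$$
W_0^\sharp(y) = \int b_\eta(\tau) \, g(Y_\tau(y)) \, \varrho(\tau, Y_\tau(y)) \, d\tau.
$$
On an interval where $g' = 1$, the difference quotients of $g(\cdot) \varrho(\tau,\cdot)$ are at least $\min \varrho - \varepsilon \operatorname{Lip}(\varrho)$. For small $\varepsilon$, the difference quotients of $W_0^\sharp$ on intervals near $\Omega$ are therefore at least $\frac14 \min \varrho$.

Moreover, $|W_0^\sharp| \le \varepsilon \max \varrho$. By \eqref{e.susp}, the function $r \int W_0 \, d\mu$ has Lipschitz constant $O(\varepsilon)$, uniformly in $\eta$. Fixing $\varepsilon$ small enough, we obtain \eqref{e.mono} for $W_0$ on all intervals in some neighborhood of $\Omega$. Choose the $J_j$ inside this neighborhood.

Finally, the Lipschitz constant of $W^\sharp - r \int W \, d\mu$ on $J_j$ is at most $C \|W\|_{C^1}$ for every $W$. So \eqref{e.mono} persists, with a smaller $c$, when $W_0$ is replaced by a trigonometric polynomial that is close to it in $C^1(M)$.
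\end{proof}

We code $P$ by the partition of $\Omega$ into the sets $\Omega_j = \Omega \cap J_j$. By an \emph{interval of $\Omega$} we mean the intersection of $\Omega$ with an interval. If $J \subset J_j$ is an interval, then $P(\Omega \cap J) = \Omega \cap P(J)$, because $K$ is invariant. Thus $P$ maps each interval of $\Omega$ that lies in some $\Omega_j$ to an interval of $\Omega$. This gives the complexity bound familiar from interval exchange transformations.

\begin{lemma}\label{l.words}
For every $n$, there are $y \in \Omega$ and $1 \le q \le d(n+1)$ such that, for each $0 \le i \le n$, the points $P^i y$ and $P^{i+q} y$ lie in the same $\Omega_j$.
\end{lemma}

\begin{proof}
Partition $\Omega$ according to the itinerary at times $0, \ldots, n$. We claim that the image of this partition under $P^n$ consists of at most $d(n+1)$ intervals of $\Omega$, each inside some $\Omega_j$. This is clear for $n = 0$. To pass from $n$ to $n+1$, we apply $P$, which gives another partition into intervals of $\Omega$, and then cut at the $d-1$ places that separate the $\Omega_j$. Each cut adds at most one interval, and the claim follows. Among any $d(n+1) + 1$ consecutive points of an orbit, two therefore have the same itinerary.
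\end{proof}

\subsection{Closing Along a Repeated Word}

For a function $F$ on $\Omega$, we write $S_q F = \sum_{i=0}^{q-1} F \circ P^i$.

\begin{lemma}\label{l.closing}
Let $y \in \Omega$ and $q \ge 1$, and put $\delta = |P^q y - y|$ and $T = S_q r(y)$. There is a closed measure $\nu$ such that $D(\nu,\mu) \le C \delta / \sqrt T$ and, for every Lipschitz function $f$ on $M$,
\begin{equation}\label{e.average}
\Big| T \int f \, d\nu - S_q f^\sharp(y) \Big| \le C \operatorname{Lip}(f) \, \delta.
\end{equation}
Consequently,
\begin{equation}\label{e.sum}
|S_q w(y)| \le C \sqrt q \, |P^q y - y|.
\end{equation}
\end{lemma}

\begin{proof}
Fix $0 < t_0 < \min r$ such that orbits starting on $\Sigma$ stay in $[-\frac12,\frac12]^2$ up to time $t_0$. Let $x(t) = \varphi_t y$ for $0 \le t \le T$. In the chart, the vector $\zeta = x(T) - x(0)$ has length $\delta < \frac14$. Define a closed curve by
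$$
\tilde x(t) = x(t) + (1 - t/t_0) \zeta \quad \text{on } [0,t_0], \qquad \tilde x(t) = x(t) \quad \text{on } [t_0,T],
$$
and let $\nu$ be the time average along it. Then \eqref{e.average} is immediate.

Equality holds in \eqref{e.sub} along $x$, and $u \in C^{1,1}$. Therefore
$$
\int_0^T L(x,\dot x) \, dt = T \mm(L) + u(x(T)) - u(x(0)) = T \mm(L) + du_y(\zeta) + O(\delta^2).
$$
Since $x$ solves the Euler--Lagrange equation, Taylor's formula and an integration by parts give
$$
\int_0^{t_0} \big( L(\tilde x, \dot{\tilde x}) - L(x,\dot x) \big) \, dt = - \partial_v L(y,X(y)) \, \zeta + O(\delta^2) = - du_y(\zeta) + O(\delta^2).
$$
The linear terms cancel, so $\int L \, d\nu - \mm(L) \le C \delta^2 / T$. Stiffness now gives the bound on $D(\nu,\mu)$.

For the last assertion, \eqref{e.average} shows that $S_q w(y) = T \int W \, d(\nu - \mu) + O(\delta)$. Apply \eqref{e.trig} and use $T \le Cq$.
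\end{proof}

\begin{lemma}\label{l.pinning}
For every large $n$, there are $z_n \in \Omega$ and $1 \le q_n \le d(n+1)$ such that
$$
|P^{q_n} z_n - z_n| \le e^{-c \sqrt n}.
$$
\end{lemma}

\begin{proof}
Take $y$ and $q$ from Lemma~\ref{l.words}, and put $\delta_i = |P^{i+q} y - P^i y|$. Since $P$ is increasing on each $J_j$, the differences $P^{i+q} y - P^i y$ have the same sign for all $0 \le i \le n$. For $0 \le a < b \le n$, it follows from \eqref{e.mono} and \eqref{e.sum} that
\begin{align*}
c \sum_{a \le i < b} \delta_i & \le \Big| \sum_{a \le i < b} \big( w(P^{i+q} y) - w(P^i y) \big) \Big| \\
& = \big| S_q w(P^b y) - S_q w(P^a y) \big| \\
& \le C \sqrt n \, (\delta_a + \delta_b).
\end{align*}
Apply Lemma~\ref{l.decay} with $\Lambda = C \sqrt n$, and take $z_n = P^{\lfloor n/2 \rfloor} y$ and $q_n = q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.stiff}]
It remains to contradict the assumption made in Subsection~\ref{ss.return}. We first show that the frequencies $\lambda(\Omega_j)$ are rational.

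Choose $\chi_j \in C_c^\infty(\Sigma)$ equal to $1$ on $\Omega_j$ and to $0$ on the rest of $\Omega$. Define a Lipschitz function $f_j$ on $M$, vanishing outside $B_\eta$, by
$$
f_j(\tau, Y_\tau(y)) = \frac{b_\eta(\tau) \chi_j(y)}{\varrho(\tau, Y_\tau(y))}.
$$
On $\Omega$, the function $f_j^\sharp$ is the indicator function of $\Omega_j$.

Apply Lemma~\ref{l.closing} to $z_n$ and $q_n$, and call the resulting measure and period $\nu_n$ and $T_n$. Then $D(\nu_n,\mu) \le C e^{-c\sqrt n}$. We use \eqref{e.lip} with $R = n^3$. As $R^{1/8} = n^{3/8} = o(\sqrt n)$, this gives $\int f_j \, d(\nu_n - \mu) = O(n^{-3})$. By \eqref{e.average} and \eqref{e.susp}, the integers $N_{n,j} = S_{q_n} f_j^\sharp(z_n)$ satisfy
$$
\frac{N_{n,j}}{T_n} = \frac{\lambda(\Omega_j)}{\bar r} + O(n^{-3}).
$$
Summing over $j$, we get $q_n / T_n = 1/\bar r + O(n^{-3})$. Hence
$$
\frac{N_{n,j}}{q_n} = \lambda(\Omega_j) + O(n^{-3}).
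$$
The fractions obtained for $n$ and $n+1$ have denominators $O(n)$ and differ by $O(n^{-3})$. So they are equal for all large $n$, and their limit $\lambda(\Omega_j)$ is rational. Let $Q$ be a common denominator of $\lambda(\Omega_1), \ldots, \lambda(\Omega_d)$.

Now consider $\theta(y) = \lambda \{ y' \in \Omega : y' \le y \}$. Since $\lambda$ has no atoms, $\theta$ maps $\Omega$ continuously onto $[0,1]$. Both $\{\Omega_i\}$ and $\{P\Omega_i\}$ are partitions into intervals of $\Omega$, and $P$ preserves $\lambda$ and the order on each $\Omega_i$. For $y \in \Omega_j$ we therefore have
$$
\theta(Py) - \theta(y) = \sum_{i \, : \, P\Omega_i < P\Omega_j} \lambda(\Omega_i) - \sum_{i \, : \, \Omega_i < \Omega_j} \lambda(\Omega_i) \in Q^{-1} \Z.
$$
Thus $\theta$ takes only finitely many values along an orbit of $P$. This is impossible, because the orbits are dense in $\Omega$.
\end{proof}

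\subsection{Proof of the Conjecture in Higher Genus}

\begin{proof}[Proof of Theorem~\ref{t.mane}]
Part (a) follows from Lemma~\ref{l.stiff} and Theorem~\ref{t.stiff}.

The set in (b) is open by Proposition~\ref{p.ci}. To prove that it is dense, let $V_0 \in C^\infty(M)$. By (a), applied to $L + V_0$, there is $V_1$ arbitrarily close to $V_0$ such that $L + V_1$ has a minimizing measure on an equilibrium or a periodic orbit. Choose a smooth $U \ge 0$ that vanishes exactly on the projection of this orbit. For $\varepsilon > 0$ we have $\mm(L + V_1 + \varepsilon U) = \mm(L + V_1)$, and the orbit is still minimizing. A function $u$ that satisfies \eqref{e.sub} for $L + V_1$ also satisfies it for $L + V_1 + \varepsilon U$, now with equality only on the orbit. So the Aubry set of $L + V_1 + \varepsilon U$ is this orbit. Take $\varepsilon$ small and apply Proposition~\ref{p.ci}.
\end{proof}

Since the result holds with probability one, it can be combined with Fubini's theorem. Fix smooth closed one-forms $\alpha_c$ that represent the classes $c \in H^1(M,\R)$ and depend linearly on $c$.

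\begin{corollary}
Let $L$ be a Tonelli Lagrangian on a closed connected orientable surface. Almost surely, for Lebesgue almost every $c$, the Lagrangian $L + V_\xi - \alpha_c$ has a unique minimizing measure. Its support is an equilibrium, a periodic orbit, or {\rm (}on the torus only{\rm )} a minimal invariant Lipschitz graph over $M$.
\end{corollary}

\begin{proof}
Each $L - \alpha_c$ is Tonelli, and the events in the proof of Lemma~\ref{l.stiff} are Borel in $(c,\xi)$. So almost surely $L + V_\xi - \alpha_c$ is stiff for almost every $c$, and Theorem~\ref{t.stiff} applies.
\end{proof}

\section{Cantori of Twist Maps}\label{sec.4}

In this section the rotation number is held fixed, so Cantor sets can persist under perturbation. The two lemmas of Section~\ref{sec.2} will show instead that they are hyperbolic.

Let $h \in C^\infty(\R^2)$ satisfy $h(x+1,x'+1) = h(x,x')$ and $\sup \partial_1 \partial_2 h < 0$. For $V \in C^\infty(\T)$, the function $h(x,x') + V(x)$ generates an area preserving twist map of the cylinder. A sequence $(x_i)_{i \in \Z}$ is \emph{minimizing} if no change at finitely many sites lowers $\sum (h(x_i,x_{i+1}) + V(x_i))$.

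We recall the following facts from \cite{Ba}. For irrational $\omega$, the recurrent minimizing orbits with rotation number $\omega$ form a compact minimal set $\CM_\omega$. It projects injectively onto the whole circle or onto a Cantor set, and in the second case it is called a \emph{cantorus}. There is a continuous nondecreasing $\Theta : \R \to \R$, constant on each gap of the projection, such that $\Theta(x+1) = \Theta(x) + 1$ and $\Theta(x_{i+1}) = \Theta(x_i) + \omega$ along the orbits in $\CM_\omega$.

The Hessian of the action at $x = (x_i)$ is the Jacobi matrix $H_x$ with entries
\begin{align*}
H_x(i,i+1) & = \partial_1 \partial_2 h(x_i,x_{i+1}), \\
H_x(i,i) & = \partial_2^2 h(x_{i-1},x_i) + \partial_1^2 h(x_i,x_{i+1}) + V''(x_i).
\end{align*}
Aubry, MacKay, and Baesens \cite{AMB} proved the following criterion.

\begin{prop}\label{p.amb}
If there is $c > 0$ such that $H_x \ge c$ on $\ell^2(\Z)$ for all orbits $x$ in a compact invariant set, then this set is uniformly hyperbolic.
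\end{prop}

We use the random potential \eqref{e.random} with $M = \T$ and $N = 1$.

\begin{theorem}\label{t.cantori}
Let $E(V)$ be the set of irrational $\omega$ for which $\CM_\omega$ is a cantorus that is not uniformly hyperbolic. Then almost surely $\dim_H E(V_\xi) \le 1/2$. Moreover, for each fixed irrational $\omega$, almost surely $\omega \notin E(V_\xi)$.
\end{theorem}

Fix a rational $\varepsilon \in (0,\frac14)$, a compact interval $I$ with rational endpoints and length less than one, and a trigonometric polynomial $W$ with $W' \ge 1$ on $I$. A \emph{Farey interval of order $n$} is a component $F$ of the complement of the fractions with denominator at most $n$. The word $(\lfloor i\omega \rfloor)_{|i| \le n}$ is the same for all $\omega \in F$. We attach to it the minimization problem
$$
Z_F = \prod_{|i| \le n} \big( I + \lfloor i\omega \rfloor \big), \qquad A(z) = \sum_{i=-n}^{n-1} h(z_i,z_{i+1}) + \sum_{|i| \le n} V(z_i),
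$$
with the observable $G(z) = \sum_{|i| \le n} W(z_i)$. Put $\Lambda = n^{1-\varepsilon}$. We call $F$ \emph{good} for $V$ if $s = 0$ is $\Lambda$-regular for this problem, and \emph{bad} otherwise.

\begin{lemma}\label{l.good}
Suppose that $\omega$ is irrational and that the projection of $\CM_\omega$ lies in $\operatorname{int} I + \Z$. If the Farey interval of order $n$ containing $\omega$ is good for infinitely many $n$, then $\CM_\omega$ is uniformly hyperbolic.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $h$, $V$, $I$, and $\omega$. Normalize $\Theta$ so that $\Theta(I) = [0,1]$. Choose an orbit $x$ in $\CM_\omega$ such that $\theta = \Theta(x_0)$ is not in $\Z + \omega\Z$. Then $x_i \in I + \lfloor \theta + i\omega \rfloor$ for all $i$. Take a large $n$ for which the interval $F \ni \omega$ is good, and let $z$ minimize $A$ on $Z_F$.

Consider any window of $n+1$ consecutive sites. If $j$ is the site of the window at which the fractional part of $\theta + j\omega$ is smallest, then
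$$
\lfloor \theta + i\omega \rfloor = \lfloor \theta + j\omega \rfloor + \lfloor (i-j)\omega \rfloor
$$
throughout the window. After shifting the index of $x$ and subtracting an integer, we may thus assume that the window lies in $[-n,n]$, and that $x_i$ and $z_i$ belong to the same translate of $I$ at each of its sites. Put $\delta_i = |x_i - z_i|$.

Let $a < b$ be sites of the window. Define $z'_i = \max(z_i,x_i)$ and $x'_i = \min(z_i,x_i)$ for $a < i < b$, and leave $z$ and $x$ unchanged elsewhere. We compare the total action of the pair $(z',x')$ with that of $(z,x)$. The terms involving $V$ have the same sum. On bonds with both ends strictly between $a$ and $b$, the sum of the two terms involving $h$ does not increase, because $\partial_1 \partial_2 h < 0$. On the two boundary bonds, it increases by at most $C\delta_a \delta_{a+1}$ and $C\delta_{b-1} \delta_b$. Since $x$ is minimizing, we conclude that
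$$
A(z') - A(z) \le C (\delta_a \delta_{a+1} + \delta_{b-1} \delta_b).
$$
On the other hand, $z' \in Z_F$ and $G(z') - G(z) \ge \sum_{a<i<b} (x_i - z_i)_+$. We apply Lemma~\ref{l.regular}(b), and then repeat the argument with maximum and minimum exchanged. The result is
$$
\sum_{a<i<b} \delta_i \le C \Lambda (\delta_a + \delta_{a+1} + \delta_{b-1} + \delta_b).
$$
By Lemma~\ref{l.decay}, $\delta_i \le e^{-c n^\varepsilon}$ on the middle third of the window. In particular, $z_i$ is an interior point of its interval there.

Let $\psi$ be a real vector supported in the middle third, away from its two end sites. We apply Lemma~\ref{l.regular}(b) to $z + t|\psi|$ and let $t \to 0$. The first variation of $A$ vanishes, so
$$
\|\psi\|_2^2 \le \|\psi\|_1^2 \le 2\Lambda^2 \langle |\psi|, H_z |\psi| \rangle \le 2\Lambda^2 \langle \psi, H_z \psi \rangle.
$$
The last step holds because the off-diagonal entries are negative. The relevant entries of $H_x$ and $H_z$ differ by $O(e^{-cn^\varepsilon})$, and the window was arbitrary. Hence
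$$
\langle \psi, H_x \psi \rangle \ge \tfrac14 \Lambda^{-2} \|\psi\|_2^2
$$
for every $\psi$ supported in an interval of length at most $n/4$.

Choose cutoffs $\chi_l$ supported in such intervals, with bounded overlap, $\sum_l \chi_l^2 = 1$, and $|\chi_l(i+1) - \chi_l(i)| \le C/n$. For every real $\psi \in \ell^2(\Z)$,
$$
\langle \psi, H_x \psi \rangle = \sum_l \langle \chi_l \psi, H_x \chi_l \psi \rangle + \sum_{i,l} H_x(i,i+1) \psi_i \psi_{i+1} \big( \chi_l(i+1) - \chi_l(i) \big)^2.
$$
It follows that $H_x \ge \frac14 n^{-2+2\varepsilon} - Cn^{-2}$, which is positive for large $n$. The orbit $x$ is dense in $\CM_\omega$, so the same bound holds for all orbits in $\CM_\omega$. Proposition~\ref{p.amb} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.cantori}]
Let $F$ be a Farey interval of order $n$. The set of $V$ for which $F$ is bad is open. By Lemma~\ref{l.regular}(a), it meets each line $\{V + sW\}$ in a set of $s$ of measure at most $Cn \Lambda^{-2} = Cn^{-1+2\varepsilon}$. The part of $V_\xi$ of degree at most $\deg W$ is independent of the rest, and has a bounded, compactly supported density on a space that contains $W$. Thus
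\begin{equation}\label{e.bad}
\mathbb{P}(F \text{ is bad for } V_\xi) \le C n^{-1+2\varepsilon}.
\end{equation}

Let $E_I$ be the set of $\omega \in E(V_\xi)$ whose cantorus projects into $\operatorname{int} I + \Z$. Every cantorus has a gap, so $E(V_\xi)$ is the union of the countably many sets $E_I$. By Lemma~\ref{l.good}, each $\omega \in E_I$ lies in a bad Farey interval of order $n$ for all large $n$. For a fixed $\omega$, this has probability zero by \eqref{e.bad}. This proves the second assertion.

Now let $\frac12 + \varepsilon < \beta < 1$ and $l \in \Z$. The interval $[l,l+1]$ contains at most $n^2$ Farey intervals of order $n$, so H\"older's inequality gives $\sum_F |F|^\beta \le n^{2-2\beta}$. Therefore
$$
\mathbb{E} \sum_{F \subset [l,l+1] \text{ bad}} |F|^\beta \le C n^{1 + 2\varepsilon - 2\beta} \longrightarrow 0.
$$
By Fatou's lemma, these sums almost surely tend to zero along a subsequence. For each $n_0$, the set of points of $[l,l+1]$ that lie in a bad interval for every $n \ge n_0$ then has zero $\beta$-dimensional Hausdorff measure. Hence $\dim_H E_I \le \beta$ almost surely. Letting $\varepsilon \to 0$ and $\beta \to \frac12$ along sequences, we obtain the first assertion.
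\end{proof}

Both proofs rely on a gap in the minimizing set, which leaves room for an increasing observable. An invariant torus has no gap, and we end with the question that this leaves open. Is there a Tonelli Lagrangian on $\T^2$ for which a nonempty open set of smooth potentials contains no potential with a minimizing equilibrium or periodic orbit? By Theorem~\ref{t.stiff}, almost every potential in such a set would have a minimal invariant torus. A negative answer would complete the proof of Ma\~n\'e's conjecture for orientable surfaces.

\end{document}
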